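\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage[a4paper,body={15cm,23cm}]{geometry}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assu}{Assumption}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\No}{N}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\OO}{\mathcal{O}}
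\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Et}{\breve{E}}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}
\title{Mordell-Weil groups over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $2$-converse to the theorem of Gross, Zagier and Kolyvagin over an arbitrary totally real field, for modular elliptic curves with no rational $2$-torsion and a suitable place of multiplicative reduction. This gives a form of Goldfeld's conjecture for these curves. We also deduce that every totally real field of odd degree $n$ with Galois group $S_n$ is generated by a point on an elliptic curve defined over $\QQ$. No finiteness of Tate-Shafarevich groups is assumed.
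\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K/k$ be a finite Galois extension of number fields with group $G$ and let $E/k$ be an elliptic curve. Descent bounds the $G$-module $E(K)$ from above, and it often predicts that a certain representation of $G$ occurs in it. To pass from Selmer groups to points one usually assumes that Tate-Shafarevich groups are finite, as Vavasour and Wuthrich do in their study~\cite{vw} of this module. Our aim is to construct the predicted points when the fields are totally real.

We work with a \textbf{modular} elliptic curve $E$ over a \textbf{totally real} field $k$ such that \textbf{$E(k)$ has no point of order $2$} (Assumption~\ref{mod_assu}). We also ask for \textbf{a place $v_0\nmid 2$ of multiplicative reduction at which the discriminant has odd valuation} (Assumption~\ref{mult_assu}). There is no condition on the degree or the class number of $k$, on the ramification of $2$ in $k$, or on the reduction of $E$ above~$2$.

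\begin{thm}\label{converse_thm}
Let $E/k$ satisfy these assumptions. If $\Sel_{2^\infty}(E/k)$ has $\ZZ_2$-corank $r\leq 1$, then
\[ \rk E(k)=\ord_{s=1}L(E/k,s)=r \]
and $\Sha(E/k)$ is finite.
\end{thm}

Smith~\cite{smith} has determined the distribution of these coranks in quadratic twist families. Following him, we order quadratic characters by the norm of the product of the ramified primes outside a fixed, sufficiently large finite set.

\begin{thm}\label{goldfeld_thm}
Let $E/k$ satisfy the assumptions. Among the twists of $E$ by quadratic characters unramified at $v_0$, half have analytic and algebraic rank $0$ and half have analytic and algebraic rank $1$. The Tate-Shafarevich group is finite for $100\%$ of them.
\end{thm}

The main application is to Galois modules. Given a number field $L$ of degree $n$, is there an elliptic curve over $\QQ$ with a point whose coordinates generate $L$? For a typical $L$, this amounts to realising a given $(n-1)$-dimensional representation of $S_n$ in a Mordell-Weil group. Geometric constructions give a positive answer for $n\leq 9$, by Rohrlich~\cite{rohrlich}, and for $n=10$, by Liu and Lorenzini~\cite{liu_lorenzini}. See also~\cite{suresh}. We can treat fields of any degree.

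\begin{thm}\label{sn_thm}
Let $L$ be a totally real field of degree $n\geq 3$ whose Galois closure $K$ has group $S_n$. If $n$ is even, suppose that some prime of $L$ above $2$ has odd ramification index. Let $r\in\{0,1\}$. Then there are elliptic curves $E/\QQ$, with infinitely many different $j$-invariants, such that
\[ \rk E(\QQ)=0,\qquad \rk E(L)=\ord_{s=1}L(E/L,s)=r \]
and $\Sha(E/L)$ is finite. If $r=1$, then $L=\QQ(P)$ for a point $P$ of infinite order on $E$, and the standard representation of $S_n$ occurs exactly once in $E(K)\otimes\QQ$.
\end{thm}

Here is the idea behind Theorem~\ref{converse_thm}. Analytic number theory provides \emph{some} twist $E^\delta$ with a Heegner point of infinite order, and we have to move this information to $\delta=1$. We reduce Kolyvagin's derived Heegner points for all $\delta$ modulo one auxiliary prime. The results are the coefficients of a ternary theta series. After dividing by the largest possible power of $2$, we obtain a Hilbert modular form modulo $2$, and with it a deformation of the Galois module $E[2]$. We choose the derivative so that the relevant Selmer group has order $2$. Global duality then forces the deformation to be a twist of $E[2]$ by a character. It follows that the coefficient at some square $\delta$ is odd, which proves a form of Kolyvagin's conjecture at the prime~$2$ (Theorem~\ref{kolyvagin_thm}).

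Over $\QQ$, converse theorems of rank one for odd primes go back to Skinner~\cite{skinner} and W.~Zhang~\cite{wzhang}. A converse for all curves over $\QQ$ and all primes has been announced by OpenAI~\cite{oa_goldfeld,oa_converse}; see the accounts by Burungale and Tian~\cite{bt,bt_notes}, and Sun's work~\cite{sun} on Kolyvagin classes at $2$. So Theorem~\ref{converse_thm} is new only for $k\neq\QQ$, although we use none of these results. Over other totally real fields, the converse theorems known to us rest on Iwasawa theory at odd ordinary primes unramified in the field, as in~\cite{wan} and~\cite{bjpv}. The prime $2$ is essential for Theorems~\ref{goldfeld_thm} and~\ref{sn_thm}, as it is the prime at which quadratic twisting controls Selmer groups.

Several of our ingredients are borrowed. Studying the coefficients of least $2$-adic valuation of a form of half-integral weight through Galois representations is due to Ono and Skinner~\cite{ono_skinner}, and this idea is applied to the $2$-converse in~\cite{oa_goldfeld,bt}. The reduction of Heegner points at an inert prime underlies the Jochnowitz congruences of~\cite{bd}. The passage from non-vanishing derived classes to a converse theorem is that of~\cite{kolyvagin,wzhang}. We modify Selmer groups by the method of Mazur and Rubin~\cite{mazur_rubin}.

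The article is organised as follows. Section~\ref{selmer_sec} contains the lemmas on $2$-Selmer groups and Section~\ref{mod2_sec} those on modular forms modulo $2$. In Section~\ref{heegner_sec} we construct the derived classes and their theta series. Theorems~\ref{converse_thm} and~\ref{goldfeld_thm} are proved in Section~\ref{converse_sec}, and Theorem~\ref{sn_thm} in Section~\ref{galmod_sec}.

\section{Notations}\label{notation_sec}

The field $k$ is totally real with ring of integers $\OO$, and we fix an embedding $\bar k\subset\CC$. For a finite set $\Sigma$ of primes, $\OO_\Sigma$ is the ring of $\Sigma$-integers. The finite ad\`eles of $k$ are denoted by $\Af$. For a prime $\fq$ we write $\FF_\fq$ for the residue field, $\FF_{\fq^2}$ for its quadratic extension and $\Fr_\fq$ for a Frobenius element. The number of prime factors of an ideal $\fn$ is $\omega(\fn)$.

The twist of $E$ by $\delta\in k^\times$ is $E^\delta$, and we identify $E^\delta[2]$ with $E[2]$. The root number is $w(E/k)$. A \emph{good prime} is a prime not above $2$ at which $E$ has good reduction. Restriction of cohomology classes to $k_v$ is written $\loc_v$. The following hold until the end of Section~\ref{converse_sec}.

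\begin{assu}\label{mod_assu}
The curve $E/k$ is modular and $E(k)[2]=0$.
\end{assu}
\begin{assu}\label{mult_assu}
There is a place $v_0\nmid2$ of multiplicative reduction with $\ord_{v_0}(\Delta_E)$ odd.
\end{assu}

Both pass to twists unramified at $v_0$. The sign $w(E^\delta/k)$ depends only on the square classes of $\delta$ at the bad places and the places above $2$ and $\infty$. It changes if the class at $v_0$ alone is changed from one unit class to the other. We use three known results for curves satisfying the assumptions.

\begin{enumerate}[label=(\Alph*)]
\item\label{parity_fact} If $s$ is the corank of $\Sel_{2^\infty}(E/k)$, then $w(E/k)=(-1)^s$ by~\cite{dd}. Moreover $s\equiv\dim\Sel_2(E/k)\pmod 2$ by the Cassels-Tate pairing.
\item\label{gzk_fact} If the analytic rank is at most $1$, then it equals the rank and $\Sha(E/k)$ is finite~\cite[Theorem~A]{szhang}.
\item\label{fh_fact} Prescribe square classes at a finite set of places containing those just listed. Then some $\delta$ in these classes gives a twist $E^\delta$ of analytic rank at most $1$~\cite[Theorem~B]{fh}.
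\end{enumerate}

\section{Selmer groups}\label{selmer_sec}

\subsection{Local conditions}

Let $W_v^\delta\subset H^1(k_v,E[2])$ be the image of the Kummer map of $E^\delta$. It depends only on the class of $\delta$ in $k_v^\times/k_v^{\times2}$ and it is its own annihilator under the Tate pairing. It is the unramified subgroup if $\ord_v(\delta)$ is even and $v$ is a good prime or $v_0$; at $v_0$ this is because the group of components has odd order.

\begin{lem}\label{ramified_lem}
Let $\fq$ be a good prime and $\varpi$ a uniformiser of $k_\fq$. Every non-zero class in $W_\fq^\varpi$ is ramified. If $\Fr_\fq$ acts trivially on $E[2]$, then the subgroups $W^\varpi_\fq$ for the two square classes of uniformisers intersect trivially.
\end{lem}
\begin{proof}
Inertia acts by $\pm1$ on the Tate module of $E^\varpi$, so $E^\varpi(k_\fq)/2$ is represented by the points $T\in E(k_\fq)[2]$. The Kummer class of $T$ on $E^\varpi$ is $\partial T+\chi_\varpi T$, where $\partial T$ is its unramified Kummer class on $E$ and $\chi_\varpi$ is the $\FF_2$-valued character of $k_\fq(\sqrt\varpi)$. Both claims follow.
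\end{proof}

Fix $N\geq1$. A \emph{Kolyvagin prime} is a good prime $\fl$ such that $\Fr_\fl$ swaps the two elements of some basis of $E[2^{N+1}]$. Then $2^{N+1}$ divides $\No\fl+1$ and the trace of Frobenius. Let $F_\fl/k_\fl$ be the unramified quadratic extension. Let $H_\fl/F_\fl$ be the abelian extension whose norm group is generated by $k_\fl^\times$ and the principal units. It is totally ramified with group $C_\fl=\FF_{\fl^2}^\times/\FF_\fl^\times$. A local class is \emph{transverse} if it becomes trivial over $H_\fl$.

For $j\leq N+1$, the module $E[2^j]$ is free of rank one over $\ZZ/2^j[\Gal(F_\fl/k_\fl)]$. Hence restriction identifies $H^1(k_\fl,E[2^j])$ with the invariants in $H^1(F_\fl,E[2^j])$, and $H^1(k_\fl,E[2])$ injects into $H^1(k_\fl,E[2^N])$. The space $H^1(k_\fl,E[2])$ is a plane in which the transverse classes form a line. This line is $W_\fl^\varpi$. Indeed, the point $T$ in the last proof is divisible by $2$ in $E(k_\fl)$, so $\partial T=0$, and $\sqrt\varpi\in H_\fl$.

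\subsection{Global classes}

For a product $\fn$ of distinct Kolyvagin primes, let $\cS^\delta(\fn)\subset H^1(k,E[2])$ be the group of classes that are transverse at all $\fl\mid\fn$ and lie in $W^\delta_v$ at all other places. We write $\cS(\fn)=\cS^1(\fn)$, so that $\cS(1)=\Sel_2(E/k)$. All these local conditions are self-dual. By Poitou-Tate duality, if we drop the condition at one place $v$, the image of the resulting group in $H^1(k_v,E[2])$ is its own annihilator.

\begin{lem}\label{step_lem}
Let $\fl\nmid\fn$ be a Kolyvagin prime. Then $\dim\cS(\fn\fl)$ is $\dim\cS(\fn)-1$ if $\loc_\fl\cS(\fn)\neq0$, and it is $\dim\cS(\fn)+1$ otherwise.
\end{lem}
\begin{proof}
The local pairings come from quadratic forms, which vanish on every $W_v^\delta$ and whose sum vanishes on global classes; see~\cite[Section~4]{poonen_rains} and~\cite[Section~5]{kmr}. After dropping the condition at $\fl$, the image at $\fl$ is therefore an isotropic line. There are only two such lines, the unramified and the transverse one. They give the first and the second case respectively.
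\end{proof}

A cocycle $y$ defines an affine action $P\mapsto gP+y(g)$ on the four points of $E[2]$, and so a homomorphism $\Gal(\bar k/k)\to S_4$. If $y$ is unramified at a good prime $\fq$, then $\loc_\fq y\neq0$ exactly when $\Fr_\fq$ has no fixed point.

\begin{lem}\label{chebotarev_lem}
The Galois group of $k(E[2])/k$ is $S_3$, and every non-zero class in $H^1(k,E[2])$ gives a surjection onto $S_4$. Let $D$ and $\delta$ be totally positive with even valuation at $v_0$. Let $Y\subset H^1(k,E[2])$ be a finite group of classes unramified at $v_0$ and let $\lambda\in\Hom(Y,\FF_2)$. Then there are infinitely many Kolyvagin primes $\fl$ at which $\delta$ is a square, $-D$ is not a square, and $\ker(\loc_\fl\vert_Y)=\ker\lambda$.
\end{lem}
\begin{proof}
Put $k'=k(E[2^\infty],\sqrt\delta,\sqrt{-D})$. A generator $u$ of an inertia group at $v_0$ in $\Gal(k'/k)$ fixes both square roots. It acts on $T_2E$ as a transvection that is non-trivial modulo $2$. As $E(k)[2]=0$, the image modulo $2$ is $S_3$. The claim about $S_4$ follows because $E[2]$ is simple and $H^1(S_3,E[2])=0$.

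Choose a conjugate $u'$ of $u$ with a different axis modulo $2$. In the basis given by the two axes, $u$ and $u'$ are elementary matrices with unit entries. So they generate topologically a subgroup $\Omega\cong\SL_2(\ZZ_2)$. It is normal, since it consists of all elements of determinant $1$ that fix both square roots. Multiplying a complex conjugation by an element of $\Omega$, we find $\sigma$ that swaps the elements of a basis of $T_2E$, fixes $\sqrt\delta$ and moves $\sqrt{-D}$.

Suppose that $0\neq y\in Y$ becomes trivial over $k'$. Then $\Gal(k'/k)$ surjects onto $S_4$, and $u$ and $u'$ map to transpositions because $y$ is unramified at $v_0$. This is impossible, as two transpositions never generate a normal subgroup of $S_4$. Since $E[2]$ is absolutely simple, evaluation now maps $\Gal(\bar k/k')$ onto $\Hom(Y,E[2])$. Hence $\sigma$ has a lift $\tilde\sigma$ such that $y(\tilde\sigma)\in E[2]/(\sigma-1)\cong\FF_2$ equals $\lambda(y)$ for all $y\in Y$. Apply Chebotarev's theorem.
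\end{proof}

\begin{lem}\label{auxiliary_lem}
Suppose that $\cS(\fn)=\{0,\xi\}$. Let $\fr\nmid\fn$ be a Kolyvagin prime and $\fq\nmid\fn\fr$ a good prime, with $\loc_\fr\xi\neq0$ and $\loc_\fq\xi\neq0$. Then there are a uniformiser $\varpi$ of $k_\fq$ and a class $y\in H^1(k,E[2])$ such that $y$ is ramified at $\fr$ and at $\fq$, lies in $W_\fq^\varpi$ at $\fq$, and satisfies the conditions defining $\cS(\fn)$ at all other places.
\end{lem}
\begin{proof}
Drop the condition at $\fq$ from $\cS(\fn)$. The resulting group injects into $H^1(k_\fq,E[2])$, so its dimension is $\dim E(k_\fq)[2]\leq2$. At most two of its elements are non-zero at $\fr$. One is $\xi$, which lies in no $W_\fq^\varpi$. If there is a second, then $\Fr_\fq$ is trivial on $E[2]$, and by Lemma~\ref{ramified_lem} we can choose $\varpi$ so that it does not lie in $W_\fq^\varpi$.

The Selmer group with the condition $W^\varpi_\fq$ at $\fq$ is then locally trivial at $\fr$. By duality, dropping its condition at $\fr$ produces a class $y$ ramified at $\fr$. This class pairs non-trivially with $\xi$ at $\fr$. By reciprocity it also does so at $\fq$, hence it is ramified there.
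\end{proof}

\section{Modular forms modulo 2}\label{mod2_sec}

Let $\GG$ be a finite group and $R$ a commutative $\FF_2$-algebra. By a \emph{pseudo-representation} we mean a class function $t\colon\GG\to R$ and a character $d\colon\GG\to R^\times$ with the following property. Extend $t$ linearly to $R[\GG]$, and let $\mathcal A$ be the quotient of $R[\GG]$ by the two-sided ideal of all $x$ with $t(x\GG)=0$. Then, for all $g,h\in\GG$, we require in $\mathcal A$ that
\begin{align}
g^2&=t(g)\,g+d(g),\label{ch1_eq}\\
gh+hg&=t(g)\,h+t(h)\,g+t(gh)+t(g)\,t(h).\label{ch2_eq}
\end{align}
These are the Cayley-Hamilton identity for $2\times2$ matrices and its polarisation, read modulo $2$. If $\GG$ is a Galois group over $k$, we define $T_\fa\in R$ for ideals $\fa$ prime to the ramification by multiplicativity and
\begin{equation}\label{euler_eq}
\sum_{e\geq0}T_{\fq^e}X^e=\bigl(1+t(\Fr_\fq)X+d(\Fr_\fq)X^2\bigr)^{-1}.
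\end{equation}

\subsection{Theta series}

Let $\Sigma'$ be a finite set of primes containing those that divide $2$ or the different of $k$. Let $(V',Q)$ be a totally positive definite ternary quadratic space over $k$. A \emph{theta series of level $\Sigma'$} is a series $\Theta=\sum_{b\in V'}\Phi(b)\,q^{Q(b)}$, where $\Phi$ is a rational linear combination of characteristic functions of cosets $b_0+\Lambda$. Here $\Lambda$ is an $\OO$-lattice that is self-dual outside $\Sigma'$, and $b_0\in\OO_{\Sigma'}\Lambda$. Given an ideal $\ff$ with support $\Sigma'$, we write $\delta\sim\delta'$ if $\delta/\delta'$ is totally positive and congruent to $1$ modulo $\ff$.

\begin{prop}\label{hecke_prop}
Let $\Theta$ be a theta series of level $\Sigma'$ with integer coefficients, and let $c(\delta)\in\FF_2$ be the coefficient of $q^\delta$ modulo $2$. Let $\ff$ be a sufficiently divisible ideal with support $\Sigma'$, and suppose that $c(\varepsilon\delta)=c(\delta)$ for all $\delta$ and all $\varepsilon\in\OO^\times$ with $\varepsilon\sim1$. Let $\delta_1\neq 0$ satisfy $c(\delta_1)=1$. Then there are
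\begin{itemize}[nosep]
\item a finite Galois extension $M/k$, unramified at the primes outside $\Sigma'$,
\item a pseudo-representation of $\Gal(M/k)$ with values in a finite $\FF_2$-algebra $R$, which is spanned by the $T_\fa$ for the ideals $\fa$ of $\OO_{\Sigma'}$, and
\item a linear form $\phi\colon R\to\FF_2$ whose kernel contains no non-zero ideal,
\end{itemize}
such that $\phi(T_\fa)=c(\delta)$ if $\fa$ has a generator $\delta\sim\delta_1$, and $\phi(T_\fa)=0$ if it has none.
\end{prop}
\begin{proof}
By the transformation law of theta series~\cite{shimura}, $\Theta^4$ is a Hilbert modular form of weight $6$ for the principal congruence subgroup of level $\ff$ in $\SL_2(\OO)$. Let $\mathcal E$ be the group of units $\varepsilon\sim1$. Then $\Theta(\varepsilon^2z)^4=\Theta(z)^4$ for $\varepsilon\in\mathcal E$. So
\[ \Psi(z)=\prod_{\varepsilon\in\mathcal E/\mathcal E^2}\Theta(\varepsilon z)^4=\sum_\delta\beta(\delta)\,q^\delta \]
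is modular, of even parallel weight, for all matrices in $\GL_2(\OO)$ that have totally positive determinant and are congruent to $1$ modulo $\ff$. Put $2^m=4\,[\mathcal E:\mathcal E^2]$. By hypothesis $\Psi\equiv\Theta^{2^m}$, so $\beta(2^m\delta)\equiv c(\delta)\pmod2$.

View $\Psi$ as an ad\`elic form on $\GL_2$ of principal level $\ff$ that vanishes on all other connected components. It is a finite sum of eigenforms, cuspidal or Eisenstein, for the Hecke operators outside $\Sigma'$. Write $\lambda_j(\fa)$ for their eigenvalues. Evaluate the Whittaker function at an id\`ele that equals $2^m\delta_1$ at $\Sigma'$ and generates $\fa$ elsewhere. The Whittaker function of each eigenform factors at the unramified places, so there are constants $\gamma_j\in\CC$ with
\begin{equation}\label{whittaker_eq}
\sum_j\gamma_j\lambda_j(\fa)=\begin{cases}\beta(2^m\delta)&\text{if $\fa$ has a generator $\delta\sim\delta_1$,}\\0&\text{otherwise.}\end{cases}
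\end{equation}
Let $\mathbb T\subset\prod_j\bar\QQ$ be the ring generated by the elements $T_\fa=(\lambda_j(\fa))_j$. It is finite over $\ZZ$, and the left side of~\eqref{whittaker_eq} defines an additive map $\phi\colon\mathbb T\to\CC$.

Each homomorphism $\mathbb T\to\bar\QQ_2$ has a two-dimensional Galois representation attached to it, unramified outside $\Sigma'$, in which $\Fr_\fq$ has trace $T_\fq$ and determinant $T_\fq^2-T_{\fq^2}$. This is~\cite{taylor} for cusp forms and class field theory for Eisenstein series. By Chebotarev's theorem, the trace and determinant take values in $\mathbb T\otimes\ZZ_2$. Reducing them, we get a pseudo-representation of a finite group $\Gal(M/k)$ with values in $\mathbb T/2\mathbb T$, for which~\eqref{euler_eq} holds.

In particular, $T_{\fq^e}$ modulo $2\mathbb T$ depends only on $e$ and on the class of $\Fr_\fq$ in $\Gal(M/k)$. In any product of such operators we may therefore make the primes distinct. So the $T_\fa$ span $\mathbb T/2\mathbb T$, and their $\ZZ$-span has odd index in $\mathbb T$. By~\eqref{whittaker_eq}, $\phi$ takes values in $\ZZ_{(2)}$ and we may reduce it modulo $2$. Let $R$ be the quotient of $\mathbb T/2\mathbb T$ by the largest ideal in the kernel.
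\end{proof}

\subsection{Representation theory}

\begin{prop}\label{rigid_prop}
Let $\GG\to S_4$ be surjective and let $(t,d)$ be a pseudo-representation of $\GG$. Let $g_0\in[\GG,\GG]$ be an element of $3$-power order that maps to a $3$-cycle. Suppose that $t(g_0)^2=1$, and that $t(g)=0$ whenever the image of $g$ has no fixed point. Then there is a character $\psi\colon\GG^+\to R^\times$ of the preimage of $A_4$, trivial on $[\GG,\GG]$, such that
\[ d(g)=\psi(g^2)\qquad\text{and}\qquad t(g)=\begin{cases}\psi(g)&\text{if $g$ maps to a $3$-cycle,}\\0&\text{otherwise.}\end{cases} \]
\end{prop}
\begin{proof}
We calculate in $\mathcal A$, which contains $R$ because $t(g_0)$ is a unit. By~\eqref{ch2_eq}, two group elements of trace zero commute in $\mathcal A$ if and only if their product has trace zero. Let $\NN_0$ be the kernel of $\GG\to S_4$ and $\NN$ the preimage of the normal subgroup of order $4$.

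Let $h\in\NN\setminus\NN_0$. If $h'\in\NN$ lies outside the subgroup $\langle h\rangle\NN_0$, then $h$, $h'$ and $hh'$ have trace zero, so $h$ and $h'$ commute. The complement of a proper subgroup generates $\NN$. Applying this first to $h'$ and then to $h$, we see that $\NN$ has commutative image in $\mathcal A$. Each element of $\NN_0$ is a product of two elements of $\NN\setminus\NN_0$, so $t$ vanishes on all of $\NN$.

Let $s$ map to a $4$-cycle. For $h\in\NN_0$, the elements $s$, $h$ and $sh$ have trace zero, so $s$ and $h$ commute. Such $s$ generate $\GG$, hence $\NN_0$ is central in $\mathcal A$. Also $s^2=d(s)$ by~\eqref{ch1_eq}. Since $\NN_0$ and these squares generate $\NN$, every $h\in\NN$ is central. Then~\eqref{ch2_eq} reads $t(g_0)\,h=t(g_0h)$, so $h$ is a scalar $\psi(h)\in R^\times$. Any element outside $\GG^+$ has the form $sh$ and therefore has trace zero.

We have $d(g_0)=1$, and~\eqref{ch1_eq} gives $g_0^3=t(g_0)$. This scalar has square $1$ and $3$-power order. Therefore $g_0^3=1$ and $t(g_0)=t(g_0^2)=1$. Now $\psi(g_0^ih)=\psi(h)$ defines a character of $\GG^+$ that agrees with $t$ outside $\NN$. It is invariant under conjugation by $\GG$, so it is trivial on $[\GG,\GG^+]=[\GG,\GG]$. The formula for $d$ follows from~\eqref{ch1_eq} and $g_0^2+g_0=1$.
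\end{proof}

\section{Heegner points}\label{heegner_sec}

\subsection{A family of points}

Let $r\in\{0,1\}$ be the parity of $\dim\Sel_2(E/k)$, so that $w(E/k)=(-1)^r$ by~\ref{parity_fact}. Using~\ref{fh_fact} and the freedom at $v_0$, choose a totally positive $D$, of even valuation at $v_0$, such that $\Et=E^{-D}$ has analytic rank $1-r$. Write $a_\fq$ for the traces of Frobenius on $\Et$.

Let $\Sigma$ be a finite set of primes containing the bad primes of $E$ and all primes occurring in $2$, $D$ or the different. We take it so large that $\OO_\Sigma$ is principal and that any unit of $\OO$ which is a square at all $v\in\Sigma$ is a square. Put
\[ \DD=\bigl\{\delta\in\OO_\Sigma\bigm\vert\delta\text{ is totally positive and a square at all }v\in\Sigma\bigr\} \]
and $F_\delta=k(\sqrt{-D\delta})$. The twist of $\Et$ by $F_\delta/k$ is $E^\delta$. As $F_\delta/k$ is unramified at $v_0$, the group $\Gal(F_\delta(E[2])/F_\delta)$ is still $S_3$. Hence $\Et(F_\delta^{\mathrm{ab}})$ has no point of order $2$. By~\ref{fh_fact} there is a square-free $\delta_*\in\DD$ such that $E^{\delta_*}$ has analytic rank $r$. Then $\Et$ has analytic rank $1$ over $F_{\delta_*}$.

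Let $B/k$ be the quaternion algebra that is split at the real place $k\subset\RR$, ramified at the other real places, and determined at the finite places by the local root numbers of $\Et/F_{\delta_*}$, as in~\cite[Chapter~1]{yzz}. It is split outside $\Sigma$ and it contains all the fields $F_\delta$ with $\delta\in\DD$. Let $\bG$ be the algebraic group $B^\times/k^\times$. The Shimura curve $X_U/k$ has complex points
\[ \bG(k)\backslash(\CC\setminus\RR)\times\bG(\Af)/U, \]
apart from possible cusps. The morphisms $X_U\to\Et$ that kill the Hodge class form, after tensoring with $\QQ$ and passing to the limit over $U$, an irreducible representation of $\bG(\Af)$: the Jacquet-Langlands transfer of the representation attached to $\Et$. Fix a non-constant such morphism $f$, where $U_\fq=\mathrm{PGL}_2(\OO_\fq)$ for $\fq\notin\Sigma$ and $U_v$ is torsion-free for every $v\in\Sigma$. Up to torsion, the Hecke operator at $\fq\notin\Sigma$ multiplies $f$ by $a_\fq$.

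Let $V\subset B$ be the elements of trace zero, with the quadratic form $Q(b)=-b^2/D$. If $Q(b)=\delta\in\DD$, identify $k(b)$ with $F_\delta$ by sending $b$ to the root with positive imaginary part. Let $z_b\in\CC\setminus\RR$ be the fixed point of $b$ with this eigenvalue, and let $\bT_b\subset\bG$ be the torus $k(b)^\times/k^\times$. By Shimura's reciprocity law, the points $[z_b,g]$ are defined over $F_\delta^{\mathrm{ab}}$, and $\Gal(F_\delta^{\mathrm{ab}}/F_\delta)$ acts on them through left multiplication by $\bT_b(\Af)$. Complex conjugation sends $[z_b,g]$ to $[\bar z_b,g]=[z_{-b},g]$; see~\cite{milne_shih}. The group $\bT_b(k)$ is discrete in $\bT_b(\Af)$, so it acts freely on $\bG(\Af)/U$.

We use the Gross-Zagier formula of Yuan, Zhang and Zhang~\cite[Theorems~1.2 and~1.3]{yzz} in the following form.
\begin{enumerate}[label=(\Alph*),start=4]
\item\label{yzz_fact} Let $Q(b)=\delta\in\DD$. The curve $\Et$ has analytic rank $1$ over $F_\delta$ if and only if the sum of $f([z_b,g])$ over some $\bT_b(\Af)$-orbit in $\bT_b(k)\backslash\bG(\Af)/U$ has infinite order.
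\end{enumerate}

A \emph{weight} is a function $\varphi\colon V\otimes\Af\to\ZZ$ of the following kind. Outside $\Sigma$ it is the characteristic function of the integral matrices. Its component $\varphi_\Sigma$ is locally constant and invariant under conjugation by $U_\Sigma$, with compact support on which $Q$ is a non-zero square at each $v\in\Sigma$. For $\delta\in\DD$ put
\begin{equation}\label{heegner_eq}
P(\delta)=\sum_{g\in\bT_b(k)\backslash\bG(\Af)/U}\varphi(g^{-1}bg)\,f([z_b,g])\ \in\Et(F_\delta),
\end{equation}
where $Q(b)=\delta$. The sum is finite. It does not depend on $b$, as all choices are conjugate under $\bG(k)$.

\begin{lem}\label{weight_lem}
There are a weight $\varphi$ and an element $\delta_0\in\DD$ such that $P(\delta_0)$ has infinite order, $\varphi$ is even or odd in each of the variables $b_v$ with $v\in\Sigma$, and $\varphi(-b)=(-1)^r\varphi(b)$.
\end{lem}
\begin{proof}
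Let $Q(b)=\delta_*$. The conductor of $g\in\bG(\Af)$ is the set of $a\in k$ such that $a\,g^{-1}bg$ is integral outside $\Sigma$. It is an ideal of $\OO_\Sigma$. By the theory of optimal embeddings, it determines the $\bT_b$-orbit of $gU$ outside $\Sigma$. Among the orbits in~\ref{yzz_fact} whose sum has infinite order, choose one whose conductor $a\OO_\Sigma$ has least norm, and let $g$ belong to it. Put $\delta_0=a^2\delta_*$.

Choose $\varphi_\Sigma$ so that its restriction to the quadric $Q=\delta_0$ is the characteristic function of the $U_\Sigma$-orbit of $a\,g_\Sigma^{-1}bg_\Sigma$. Then $P(\delta_0)$ is the sum over the chosen orbit plus sums over orbits whose conductor properly divides $a$. So it has infinite order. Decomposing $2^{\#\Sigma}\varphi$ under the sign changes, we may assume that $\varphi$ is even or odd in each variable. Complex conjugation multiplies $P(\delta_0)$ by the total sign of $\varphi$. By~\ref{gzk_fact}, applied to $\Et$ and $E^{\delta_*}$, it acts on $\Et(F_{\delta_0})\otimes\QQ$ by $(-1)^r$.
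\end{proof}

We fix $\varphi$ and $\delta_0$. They do not depend on $N$.

\subsection{Derived classes}

From now on Kolyvagin primes are required to lie outside $\Sigma$ and to be inert in $k(\sqrt{-D})$. For a product $\fn$ of distinct Kolyvagin primes, let $\DD(\fn)$ be the set of $\delta\in\DD$ that are squares of units at all $\fl\mid\fn$.

Let $Q(b)=\delta\in\DD(\fn)$ and $\varphi(g^{-1}bg)\neq0$. For $\fl\mid\fn$, the coset $g_\fl U_\fl$ is the unique vertex of the Bruhat-Tits tree fixed by $\bT_b(k_\fl)$, and its neighbours are permuted simply transitively by $C_\fl$. Choose a generator $\sigma_\fl(b)=\alpha+b\in\bT_b(k_\fl)$ of $C_\fl$, with $\alpha\in\OO$ depending only on $Q(b)$ modulo $\fl$. Let $g'$ be obtained from $g$ by moving to a neighbour at each $\fl\mid\fn$. Define
\begin{equation}\label{derivative_eq}
f_\fn(b,g)=\sum_{0\leq i_\fl\leq\No\fl}\Bigl(\prod_{\fl\mid\fn}i_\fl\Bigr)\,f\Bigl(\Bigl[z_b,\prod_{\fl\mid\fn}\sigma_\fl(b)^{i_\fl}\,g'\Bigr]\Bigr).
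\end{equation}
We consider this in $\Et(H)/2^N$, for any abelian extension $H/F_\delta$ over which the points are defined. It does not depend on $g'$, because $2^N$ divides $a_\fl$ and $\No\fl+1$ and all torsion points over $H$ have odd order. A different choice of generators multiplies it by an odd number, and inverting one generator changes its sign.

Let $P_\fn(\delta)$ be the sum~\eqref{heegner_eq} with $f_\fn(b,g)$ in place of $f([z_b,g])$. It is invariant under $\Gal(F_\delta^{\mathrm{ab}}/F_\delta)$. Since $\sigma_\fl(-b)=\sigma_\fl(b)^{-1}$, complex conjugation multiplies it by $(-1)^{r+\omega(\fn)}$. There is no $2$-torsion over $F_\delta^{\mathrm{ab}}$, so the Kummer class of $P_\fn(\delta)$ is the restriction of a unique class
\[ \kappa_\fn(\delta)\in\begin{cases}H^1\bigl(k,E^\delta[2^N]\bigr)&\text{if $r+\omega(\fn)$ is odd,}\\H^1\bigl(k,\Et[2^N]\bigr)&\text{if $r+\omega(\fn)$ is even.}\end{cases} \]
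In both cases we identify the elements killed by $2$ with $H^1(k,E[2])$.

\begin{prop}\label{classes_prop}
After multiplying $\varphi$ by a positive integer independent of $N$, the following hold for all $\fn$ and all $\delta\in\DD(\fn)$.
\begin{enumerate}[label=(\roman*),nosep]
\item\label{local_item} At each place $v\nmid\fn$, the class $\kappa_\fn(\delta)$ lies in the image of the Kummer map.
\item\label{transverse_item} For $\fl\mid\fn$, the class $\loc_\fl\kappa_\fn(\delta)$ is transverse and has the same order as $\loc_\fl\kappa_{\fn/\fl}(\delta)$.
\item\label{unit_item} If $\varepsilon\in\OO^\times$ is close to $1$ at $\Sigma$, then $\kappa_\fn(\varepsilon\delta)$ is an odd multiple of $\kappa_\fn(\delta)$.
\item\label{hecke_item} Let $\pi$ be a totally positive generator of a prime $\fp\nmid\delta$ of $\OO_\Sigma$, close to $1$ at $\Sigma$ and at $\fn$. Then $\kappa_\fn(\pi^2\delta)=(a_\fp\pm1)\,\kappa_\fn(\delta)$.
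\end{enumerate}
The closeness required in~\ref{unit_item} and~\ref{hecke_item} does not depend on $\delta$.
\end{prop}
\begin{proof}
\ref{local_item} Let $w\nmid\fn$ be a finite place of $F=F_\delta$, and consider one $\bT_b(\Af)$-orbit in the sum. Let $H/F$ be the field of definition of $[z_b,g']$, let $I$ be its inertia group at $w$, and put $C=\prod_{\fl\mid\fn}C_\fl$. An element of $\bT_b(k)$ that lies in a compact subgroup of $\bT_b(\Af)$ has finite order. It is trivial if it also lies in a conjugate of $U_v$ for some $v\in\Sigma$ not below $w$, and such a $v$ exists. By the reciprocity law, $C$ therefore embeds into $\Gal(H/F)$ and meets $I$ trivially.

The orbit contributes a multiple of the sum of the conjugates of $f_\fn(b,g)$ under representatives of $\Gal(H/F)/C$. We may take the set of representatives stable under $I$, so the contribution is represented by a point over $H^I$. Its class in $H^1(F_w,\Et)$ is then unramified. Hence it is killed by the order of the group of components of $\Et/F_w$; see~\cite[Proposition~I.3.8]{milne}. This order is $1$ outside $\Sigma$, and it is independent of $\delta$ at $\Sigma$. Descending from $F$ to $k$ costs a factor $2$, which also deals with the real places.

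\ref{transverse_item} Locally at $\fl$, all points in~\eqref{derivative_eq} are defined over $H_\fl$, and $C_\fl$ acts trivially on their reductions. Since $2^N$ divides $\sum_{i\leq\No\fl}i$, the image of $P_\fn(\delta)$ in $\Et(H_\fl)/2^N=\Et(\FF_{\fl^2})/2^N$ is zero. So the class is transverse.

By the congruence relation~\cite[Section~4]{nekovar}, moving to a neighbour at $\fl$ changes the reduction of a point by $\Fr_\fl$. Kolyvagin's calculation, as in~\cite[Proposition~6.2]{gross} and~\cite[Section~5]{nekovar}, then shows that the value of $\kappa_\fn(\delta)$ on a generator of tame inertia is, up to an odd factor, the image of the reduction of $P_{\fn/\fl}(\delta)$ under
\[ \frac{(\No\fl+1)\,\Fr_\fl-a_\fl}{2^N}\colon\ \Et(\FF_{\fl^2})/2^N\longrightarrow\Et[2^N]. \]
As $\Fr_\fl^2-1=a_\fl\Fr_\fl-(\No\fl+1)$, this map is the Kummer isomorphism followed by $-\Fr_\fl$. A transverse class has the same order as its restriction to inertia, and restriction to $F_\fl$ is injective. The claim follows.

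\ref{unit_item} By the choice of $\Sigma$, we have $\varepsilon=u^2$ with $u$ close to $1$ or $-1$ at each $v\in\Sigma$. We may take $u>0$ in $\RR$. Replacing $b$ by $ub$ fixes $z_b$, multiplies $\varphi$ by a constant sign, and changes the generators $\sigma_\fl$.

\ref{hecke_item} Replacing $b$ by $\pi b$ only changes the weight at $\fp$. The vertices at which $b$ is integral form a set $Z$, which is a point if $\fp$ is inert in $F_\delta$ and a line if it splits. The element $\pi b$ is integral at the vertices within distance $1$ of $Z$. The characteristic function of these is the Hecke operator applied to $1_Z$, plus $1_Z$ in the inert case and minus $1_Z$ in the split case.
\end{proof}

\subsection{Reduction at an inert prime}

Let $\delta_1\in\DD(\fn\fr)$, where $\fr\nmid\fn$ is a further Kolyvagin prime. Let $\Sigma'$ consist of $\Sigma$ and the primes dividing $\fn\fr$. Put
\[ \DD'=\bigl\{\delta\in\DD(\fn)\bigm\vert\delta\equiv\delta_1\bmod\fr\bigr\}. \]
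For $\delta\in\DD'$, the prime $\fr$ is inert in $F_\delta$ and then splits completely in the fields of definition of the points in~\eqref{derivative_eq}. After fixing a place of $\bar k$ above $\fr$, we can reduce $P_\fn(\delta)$ to an element $\tilde P_\fn(\delta)\in\Et(\FF_{\fr^2})/2^N$.

\begin{prop}\label{theta_prop}
Let $\lambda\colon\Et(\FF_{\fr^2})\to\ZZ/2^N$ be a homomorphism. There is a theta series $\sum\theta(\delta)\,q^\delta$ of level $\Sigma'$ with integer coefficients such that $\theta(\delta)=0$ for $\delta\notin\DD'$ and
\[ \theta(\delta)\equiv\pm\lambda\bigl(\tilde P_\fn(\delta)\bigr)\pmod{2^N}\qquad\text{for }\delta\in\DD'. \]
\end{prop}
\begin{proof}
Let $B'$ be the totally definite quaternion algebra obtained from $B$ by changing the invariants at $\fr$ and at the split real place. Define $(V',Q)$ as for $B$, and identify $B$ with $B'$ over the finite ad\`eles $\Af^\fr$ away from $\fr$. Let $\Gamma\subset B'^\times/k^\times$ be the image of the elements that are units at $\fr$. The curve $X_U$ has good reduction at $\fr$. Its supersingular points are
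\[ \Gamma\backslash\bG(\Af^\fr)/U^\fr, \]
compatibly with the action of $\bG(\Af^\fr)$ as $U^\fr$ shrinks. Points with complex multiplication by a field in which $\fr$ is inert have supersingular reduction. For these facts see~\cite[Section~11]{carayol} and~\cite[Section~3]{cornut_vatsal}; we have divided by the centre. Let $\tilde f$ be the reduction of $f$, viewed as a function on $\bG(\Af^\fr)$.

Let $b\in V$ with $Q(b)=\delta\in\DD'$. There is exactly one vertex $g_\fr$ at which $b$ is integral, and $\bT_b(k_\fr)$ fixes it. In the limit over $U^\fr$, the point $[z_b,g_\fr]$ reduces to a coset $\Gamma h$. So $f([z_b,g_\fr g])$ reduces to $\tilde f(hg)$ for all $g\in\bG(\Af^\fr)$. In particular $\tilde f$ takes values in $\Et(\FF_{\fr^2})$.

The point $[z_b,g_\fr]$ is fixed by $1+b\in\bG(\Af^\fr)$. Therefore $h(1+b)h^{-1}$ is an element of $B'^\times$ times an id\`ele. Taking traces shows that the id\`ele lies in $k^\times$. Hence $b'=hbh^{-1}$ belongs to $V'$. Substituting $g$ for $hg$, we obtain
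\begin{equation}\label{reduction_eq}
\tilde P_\fn(\delta)=\sum_{g\in\bT_{b'}(k)\backslash\bG(\Af^\fr)/U^\fr}\varphi^\fr(g^{-1}b'g)\,\tilde f_\fn(b',g).
\end{equation}
Here $\varphi^\fr$ is the part of $\varphi$ away from $\fr$, and $\tilde f_\fn$ is defined from $\tilde f$ by~\eqref{derivative_eq}. Replacing $b'$ by $-b'$ changes the right side at most by a sign.

Fix a square root $\rho$ of $-D\delta_1$ in the residue field $\FF_{\fr^2}$ of $B'_\fr$. The residue of $b'$ is $\pm\rho$, and up to that sign we may assume it is $\rho$. All vectors in $V'$ with $Q=\delta$ are conjugate under $B'^\times$. Conjugation acts trivially on $\FF_{\fr^2}$ exactly for the elements of $\Gamma$. So the vectors with $Q=\delta$ and residue $\rho$ form one $\Gamma$-orbit, with stabiliser $\bT_{b'}(k)$.

The group $\Gamma$ acts freely on $\bG(\Af^\fr)/U^\fr$ with finitely many orbits. Let $g_1,\dots,g_m$ represent them. For $x\in V'$ with residue $\rho$ and with $Q(x)$ the square of a unit at all $\fl\mid\fn$, put
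\[ \Phi(x)=\sum_{i=1}^m\varphi^\fr(g_i^{-1}xg_i)\,\lambda\bigl(\tilde f_\fn(x,g_i)\bigr), \]
where the values of $\lambda$ are lifted to $\{0,\dots,2^N-1\}$. Put $\Phi(x)=0$ for all other $x$. Outside $\Sigma'$, each summand is the characteristic function of a self-dual lattice. At $\Sigma'$ it is locally constant with compact support, as $\tilde f_\fn(x,g_i)$ depends only on $g_i^{-1}xg_i$ modulo $\fn$. So $\Phi$ defines a theta series of level $\Sigma'$, supported on $\DD'$. Unfolding the sum of $\Phi$ over the $\Gamma$-orbit of $b'$ gives $\lambda$ applied to~\eqref{reduction_eq}.
\end{proof}

\section{The converse theorem}\label{converse_sec}

The next proposition is the heart of the proof.

\begin{prop}\label{square_prop}
Suppose that $r+\omega(\fn)$ is odd and that $\dim\cS(\fn)=1$. Then the largest order of a class $\kappa_\fn(\delta)$ with $\delta\in\DD(\fn)$ is attained at a square $\delta=a^2$.
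\end{prop}
\begin{proof}
Let $2^e$ be the largest order and let it be attained at $\delta_1$. We may assume $e\geq1$. By Proposition~\ref{classes_prop}~\ref{local_item} and~\ref{transverse_item}, the class
\[ \bar\kappa(\delta)=2^{e-1}\kappa_\fn(\delta) \]
belongs to $\cS^\delta(\fn)$ for every $\delta\in\DD(\fn)$. Write $\cS(\fn)=\{0,\xi\}$. By Lemma~\ref{chebotarev_lem} there is a Kolyvagin prime $\fr\nmid\fn$ with $\delta_1\in\DD(\fn\fr)$, at which both $\xi$ and $\bar\kappa(\delta_1)$ are non-zero.

For $\delta\in\DD'$, the point $\tilde P_\fn(\delta)$ has the same order as $\loc_\fr\kappa_\fn(\delta)$. It lies in the $(-1)$-eigenspace of $\Fr_\fr$ on $\Et(\FF_{\fr^2})/2^N$, which is cyclic of order $2^N$. Apply Proposition~\ref{theta_prop} with a $\lambda$ that is injective on this eigenspace. All $\theta(\delta)$ are divisible by $2^{N-e}$. Let $c(\delta)$ be the parity of the quotient. Then
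\begin{equation}\label{c_eq}
c(\delta)=1\quad\Longleftrightarrow\quad\delta\in\DD'\text{ and }\loc_\fr\bar\kappa(\delta)\neq0.
\end{equation}
By Proposition~\ref{classes_prop}~\ref{unit_item}, we may apply Proposition~\ref{hecke_prop} with a sufficiently divisible $\ff$. Enlarge $M$ so that it contains the $S_4$-extension cut out by $\xi$ and the ray class field of modulus $\ff\infty$. Put $\GG=\Gal(M/k)$, and choose $g_0\in[\GG,\GG]$ of $3$-power order mapping to a $3$-cycle. A prime $\fp$ with Frobenius $g_0$ has odd $a_\fp$, satisfies $H^1(k_\fp,E[2])=0$, and has a generator $\pi\sim1$.

We check the two hypotheses of Proposition~\ref{rigid_prop}. Note that $x\in R$ is zero as soon as $\phi(xT_\fa)=0$ for all $\fa$.

\medskip\noindent\emph{First, $t(g_0)^2=1$.} Given $\fa$, choose $\fp\nmid\fa$ with Frobenius $g_0$. Then $T_{\fp^2}=t(g_0)^2+1$. If $\fa$ has a generator $\delta\sim\delta_1$, then $\phi(T_{\fp^2}T_\fa)=c(\pi^2\delta)$. This is zero by Proposition~\ref{classes_prop}~\ref{hecke_item}, since $a_\fp\pm1$ is even. If $\fa$ has no such generator, then neither has $\fp^2\fa$, and the value is zero again.

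\medskip\noindent\emph{Second, $t(g)=0$ if the image of $g$ in $S_4$ has no fixed point.} Suppose instead that $\phi(t(g)T_\fa)=1$ for some $\fa$. Choose a prime $\fq\nmid\fa$ outside $\Sigma'$ with Frobenius $g$. Then $\loc_\fq\xi\neq0$, and Lemma~\ref{auxiliary_lem} provides $\varpi$ and $y$.

The class $y$ is ramified at $\fq$, while $M$ is not. So $y$ restricts to a surjection $\Gal(\bar k/M)\to E[2]$, and every element of $\GG$ has a lift at which the cocycle $y$ vanishes. We can therefore replace the prime factors of $\fa$ by distinct new primes, with the same Frobenius classes in $\GG$, at which $y$ is locally trivial. This does not change $T_\fa$. As $\phi(T_{\fq\fa})=1$, the ideal $\fq\fa$ has a generator $\delta'\sim\delta_1$.

Over the ray class field of modulus $\ff\infty$, that of modulus $\ff\fq\infty$ is totally ramified above $\fq$, hence disjoint from $M$. So we can choose two new primes with Frobenius $g_0$ and with generators $\pi_1,\pi_2\sim1$ in any prescribed non-zero residue classes modulo $\fq$. We do this in such a way that $\delta=\delta'\pi_1\pi_2$ lies in the square class of $\varpi$ at $\fq$. Then
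\[ c(\delta)=\phi\bigl(t(g)\,T_\fa\,t(g_0)^2\bigr)=1. \]
Now $y$ satisfies the local conditions of $\cS^\delta(\fn)$ at every place except $\fr$. Indeed, it lies in $W_\fq^\delta$ at $\fq$, it is trivial at the primes dividing $\fa\pi_1\pi_2$, and elsewhere the conditions are those of $\cS(\fn)$. By reciprocity, $y$ and $\bar\kappa(\delta)$ pair trivially at $\fr$. But $y$ is ramified at $\fr$, while $\loc_\fr\bar\kappa(\delta)$ spans the unramified line by~\eqref{c_eq}. This is a contradiction.

\medskip
Let $\psi$ be the character given by Proposition~\ref{rigid_prop}. We view it on the image of $\GG^+$ in $\GG^{\mathrm{ab}}$. After a further enlargement of $\ff$ in the definition of $\sim$, which we use only in the rest of this proof, the Artin symbol in $\GG^{\mathrm{ab}}$ depends only on the ray class modulo $\ff\infty$. The formula $\phi(T_{(\delta)})=c(\delta)$ for $\delta\sim\delta_1$ remains true. By~\eqref{euler_eq}, each $T_\fa$ is either zero or the value of $\psi$ at the Artin symbol of $\fa$. Moreover $T_{\fp^2}\neq0$ unless $\Fr_\fp$ maps to a $3$-cycle.

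Since $\delta_1$ is a square at every place in $\Sigma'$, there is $a_0\in k^\times$ with $a_0^2\sim\delta_1$. The ray class of $a_0\OO_{\Sigma'}$ contains a prime $\fp$ whose Frobenius does not map to a $3$-cycle, because we may multiply the Frobenius by powers of $g_0$. Write $\fp=a\OO_{\Sigma'}$ with $a\sim a_0$. The elements $T_{(a^2)}$ and $T_{(\delta_1)}$ are both non-zero, and the two ideals have the same Artin symbol. So they are equal, and $c(a^2)=c(\delta_1)=1$. By~\eqref{c_eq}, the class $\kappa_\fn(a^2)$ has order $2^e$.
\end{proof}

We can now prove a form of Kolyvagin's conjecture for $E$ over $k(\sqrt{-D})$. It needs no condition on the corank.

\begin{thm}\label{kolyvagin_thm}
Let $s=\dim\Sel_2(E/k)$, and let $\xi_\infty\in H^1(k,E[2])$ be a non-zero class unramified at $v_0$. There is a constant $\nu$ with the following property. For every $N>\nu$, there are a product $\fn$ of $\lvert s-1\rvert$ Kolyvagin primes and a square $a^2\in\DD(\fn)$ such that $\kappa_\fn(a^2)$ has order at least $2^{N-\nu}$ and $\loc_\fl\xi_\infty\neq0$ for all $\fl\mid\fn$.
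\end{thm}
\begin{proof}
As $P(\delta_0)$ has infinite order, there is $\nu$ such that its Kummer class $\kappa_1(\delta_0)$ has order at least $2^{N-\nu}$ for all $N$. Starting from $\fm=1$, we add one prime at a time until $\dim\cS(\fm)=1$.

Let $\bar\kappa$ be the multiple of $\kappa_\fm(\delta_0)$ of order $2$. Choose a linear form on the span of $\bar\kappa$, $\xi_\infty$ and $\cS(\fm)$ that is $1$ on both $\bar\kappa$ and $\xi_\infty$. If $\dim\cS(\fm)\geq2$, we can also make it non-zero on $\cS(\fm)$. Indeed, if our first choice vanishes there, then $\cS(\fm)$ meets $\langle\bar\kappa,\xi_\infty\rangle$ in at most a line, and we may change the form on a further basis vector. Lemma~\ref{chebotarev_lem} gives a Kolyvagin prime $\fl$ that realises this form and has $\delta_0\in\DD(\fm\fl)$. Since $\loc_\fl\bar\kappa\neq0$, Proposition~\ref{classes_prop}~\ref{transverse_item} shows that the order of $\kappa_{\fm\fl}(\delta_0)$ is at least that of $\kappa_\fm(\delta_0)$.

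By Lemma~\ref{step_lem}, we reach $\dim\cS(\fn)=1$ after $\lvert s-1\rvert$ steps. Then $r+\omega(\fn)$ is odd, and Proposition~\ref{square_prop} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse_thm}]
By~\ref{parity_fact}, the corank is the integer $r$ of Section~\ref{heegner_sec}. By~\ref{gzk_fact}, the group $\Sel_{2^\infty}(E/k)\oplus\Sel_{2^\infty}(\Et/k)$ has corank $1$. Let $\xi_\infty$ be the element of order $2$ in its divisible subgroup, and let $2^\mu$ kill the quotient by that subgroup. If $\fl$ is a Kolyvagin prime with $\loc_\fl\xi_\infty\neq0$, then $2^\mu$ kills every class in $\Sel_{2^N}(E/k)$ or $\Sel_{2^N}(\Et/k)$ that is trivial at $\fl$. Otherwise $\xi_\infty$ would be a multiple of that class.

Take $N>\nu+\mu\lvert s-1\rvert$, and let $\fn$ and $a$ be as in Theorem~\ref{kolyvagin_thm}. Suppose that $P(a^2)$ is a torsion point. Then it has odd order and $\kappa_1(a^2)=0$. We claim that $2^{\mu\omega(\fm)}\kappa_\fm(a^2)=0$ for all $\fm\mid\fn$. Let $\fm\neq1$ and assume this for its proper divisors. By Proposition~\ref{classes_prop}~\ref{transverse_item}, the class $2^{\mu(\omega(\fm)-1)}\kappa_\fm(a^2)$ is trivial at every $\fl\mid\fm$. By part~\ref{local_item}, it is then a Selmer class, so $2^\mu$ kills it. This proves the claim, which for $\fm=\fn$ contradicts the choice of $N$.

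Hence $P(a^2)$ has infinite order. By~\ref{yzz_fact}, the product $L(E/k,s)\,L(\Et/k,s)$ has a simple zero at $s=1$. So $E$ has analytic rank $r$, and~\ref{gzk_fact} gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{goldfeld_thm}]
Since $k(E[2])/k$ has group $S_3$, Smith's theorem~\cite[Theorem~2.14 and Example~3.3]{smith} shows that $100\%$ of the twists have $2^\infty$-Selmer corank at most $1$. Theorem~\ref{converse_thm} applies to those of them that are unramified at $v_0$, and the root number decides between rank $0$ and rank $1$. Fix a quadratic character that is unramified and non-trivial at $v_0$, and trivial at the other bad places and above $2$ and $\infty$. If the finite set used for the ordering contains its ramified primes, multiplication by this character preserves the ordering and reverses the root number.
\end{proof}

\section{The standard representation in Mordell-Weil groups}\label{galmod_sec}

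Let $L$, $K$, $n$ and $r$ be as in Theorem~\ref{sn_thm}. If $n$ is odd, then $L$ automatically has a prime above $2$ with odd ramification index. We look for a curve over $\QQ$ with $\Sel_2(E/\QQ)=0$ and $\dim\Sel_2(E/L)=r$. As in~\cite{vw}, the comparison of the two Selmer groups is governed by the cokernels of local norm maps. Put
\[ D_{L/\QQ}=\bigoplus_v\operatorname{coker}\Bigl(\No\colon E(L\otimes\QQ_v)\to E(\QQ_v)/2E(\QQ_v)\Bigr). \]

\subsection{The local norm}

\begin{lem}\label{curve_lem}
Let $p_0$ be a sufficiently large prime that splits completely in $K$. There is a curve $E/\QQ$ with reduction of type $\mathrm I_1$ at $p_0$ such that
\begin{itemize}[nosep]
\item $E/L$ is modular and $\Gal(K(E[2])/K)\cong S_3$,
\item $w(E/\QQ)=1$ and $w(E/L)=(-1)^r$, and
\item $\dim D_{L/\QQ}\leq r$.
\end{itemize}
\end{lem}
\begin{proof}
Let $S$ consist of $2$, $3$ and the primes ramified in $L$. Let $\chi=\prod\chi_v$ be the id\`ele class character given by the sign of $S_n$, and let $p_1\in S$ be a prime at which it ramifies. We prescribe an equation
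\[ y^2+xy=x^3+a_2x^2+a_4x+a_6, \]
of discriminant $\Delta$, up to congruences at finitely many primes.

At odd $p\in S$ we ask for good reduction with $2$-division polynomial irreducible modulo $p$, so that $\Delta$ is a square. At $2$ we take $(a_2,a_4,a_6)$ close to $(0,0,-1)$, so that $\Delta\equiv1\pmod8$. If $r=1$, we change the condition at $p_1$ to get $\chi_{p_1}(\Delta)=-1$, keeping good reduction. For odd $p_1$ we let the $2$-division polynomial have exactly one root. For $p_1=2$ we change the odd number $a_6$, using that $\Delta\equiv-a_6\pmod8$. At $p_0$ we ask for type $\mathrm I_1$. At one further prime $p_2\equiv1\pmod3$, we ask for good reduction with trace of Frobenius $3$.

For fixed $a_2$ and $a_4$, the discriminant is a separable quadratic polynomial in $a_6$ with leading coefficient $-432$. On our progression it has no fixed square divisor. By the square-free sieve for quadratic polynomials, we may take $\Delta$ square-free.

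The condition at $p_2$ makes $E[2]$ and $E[3]$ irreducible over $\QQ$. The inertia groups above $p_0$ act by transvections, which therefore generate $\SL_2(\FF_2)$ and $\SL_2(\FF_3)$. They fix $K(\mu_3)$. This gives the claim on $E[2]$, and it shows that $E[3]$ is absolutely irreducible over $L(\mu_3)$. By~\cite[Theorem~3]{fls}, the latter implies that $E/L$ is modular.

Let $p\mid\Delta$ and let $\sigma\in S_n$ be its Frobenius. The primes of $L$ above $p$ correspond to the cycles of $\sigma$. If the reduction at $p$ is split, it is split at all of them. Otherwise it is split exactly at the cycles of even length. In both cases, the product of the local root numbers above $p$ is $w(E/\QQ_p)^n\operatorname{sign}(\sigma)$. The real places contribute $(-1)^n$. As $\chi_\infty=1$, the product formula gives
\[ w(E/L)=w(E/\QQ)^n\prod_{p\mid\Delta}\chi_p(\Delta)=w(E/\QQ)^n\prod_{p\in S}\chi_p(\Delta)=w(E/\QQ)^n\,(-1)^r. \]

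The norm is surjective in an unramified extension if the reduction is good or of type $\mathrm I_1$; see~\cite[Section~4]{mazur}. It is surjective modulo $2$ in an extension of odd degree. So neither the places outside $S$ nor the prime $2$ contribute to $D_{L/\QQ}$. For odd $p\in S$, the group $E(\QQ_p)/2$ is trivial, except that it has order $2$ when $r=1$ and $p=p_1$. Hence $\dim D_{L/\QQ}\leq r$.

If $w(E/\QQ)=-1$, twist by a prime that splits completely in $K$, is a non-square at $p_0$, and is a square at $S$ and at the other bad primes. This multiplies $w(E/\QQ)$ by $-1$ and $w(E/L)$ by $(-1)^n$. The other properties are preserved.
\end{proof}

\subsection{Descent}

Let $\Pi=\FF_2^n$ be the permutation module, so that $H^1(L,E[2])=H^1(\QQ,E[2]\otimes\Pi)$. Let $\bar\Pi$ be its quotient by the constant vectors and let $\Pi_0\subset\bar\Pi$ be the image of the vectors of sum zero. For $n\geq3$, the $S_n$-module $\Pi_0$ is absolutely simple, the action on $\bar\Pi/\Pi_0$ is trivial, and $\bar\Pi$ has no non-zero invariants.

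\begin{proof}[Proof of Theorem~\ref{sn_thm}]
We start with the curve in Lemma~\ref{curve_lem} and twist it repeatedly. At each stage, let $m$ be $8$ times the product of the primes that are bad or lie in $S$. We twist by a prime $q\equiv1\pmod m$ such that $q$ splits completely in $L$ or $E(\QQ_q)[2]=0$. Such a twist preserves all the properties in the lemma.

Over either of the fields $\QQ$ and $L$, suppose that $\Sel_2(E)$ surjects onto the sum of the unramified local subgroups above $q$. Then $\Sel_2(E^q)$ is the kernel of this map. Indeed, by reciprocity its classes are unramified above $q$, and so they are trivial there by Lemma~\ref{ramified_lem}.

Put $M=K(E[2],\mu_m)$. The group $\Gal(M/\QQ)$ has a normal subgroup of order $3$ that fixes $K(\mu_m)$ and has no invariants on $E[2]$. Hence, for any $\FF_2[S_n]$-module $X$, restriction to $M$ is injective on $H^1(\QQ,E[2]\otimes X)$. Also, every Galois submodule of $E[2]\otimes X$ has the form $E[2]\otimes X'$, because $E[2]$ is absolutely simple over $K$.

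The dimension of $\Sel_2(E/\QQ)$ is even by~\ref{parity_fact}. If it is not zero, two independent classes map $\Gal(\bar\QQ/M)$ onto $E[2]^2$. So there is a prime $q$, split completely in $M$, at which they span the unramified subgroup. Twisting by $q$ lowers the dimension by $2$. We repeat this until $\Sel_2(E/\QQ)=0$.

Next write $\cS=\Sel_2(E/L)$, and let $\cS^+$ be the kernel of $\cS\to H^1(\QQ,E[2]\otimes\bar\Pi)$. It consists of the classes in $\cS$ that are restrictions from $\QQ$. Suppose that two classes in $\cS$ are independent modulo $\cS^+$. They map $\Gal(\bar\QQ/M)$ onto $E[2]\otimes X$ for a submodule $X\subset\bar\Pi^2$. The two projections and their sum are all non-zero on $X$. As $\bar\Pi$ has no invariants, they are also non-zero on $\sum_{g\in S_n}(g-1)X\subset\Pi_0^2$. Therefore $X\supset\Pi_0^2$.

Choose $\sigma\in\Gal(M/\QQ(\mu_m))$ that acts with order $3$ on $E[2]$ and as a $3$-cycle on $\Pi$. This is possible because a $3$-cycle is a commutator and we may multiply by the normal subgroup of order $3$. The $\sigma$-coinvariants of $E[2]\otimes\Pi$ have dimension $2$, and they are the same as those of $E[2]\otimes\bar\Pi$ and $E[2]\otimes\Pi_0$. Since $X\supset\Pi_0^2$, there is a lift of $\sigma$ at which our two cocycles span these coinvariants. Twisting by a prime with this Frobenius lowers $\dim\cS$ by $2$. It does not change $\Sel_2(E/\QQ)$, because $H^1(\QQ_q,E[2])=0$. We repeat this until $\dim\cS/\cS^+\leq1$.

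Restriction and corestriction are adjoint under the local pairings. So a class over $\QQ$ that restricts into $\cS$ is orthogonal, at every place, to the Kummer images of the norms. It thus defines a linear form on $D_{L/\QQ}$, which vanishes only if the class lies in $\Sel_2(E/\QQ)=0$. Hence $\dim\cS^+\leq r$ and $\dim\cS\leq r+1$. By~\ref{parity_fact}, both $\dim\cS$ and the corank of $\Sel_{2^\infty}(E/L)$ are equal to $r$.

Now Theorem~\ref{converse_thm} applies with $k=L$ and $v_0$ above $p_0$. It gives the statements about the rank, the analytic rank and $\Sha(E/L)$. The $j$-invariant has a pole at $p_0$, so varying $p_0$ gives infinitely many. If $r=1$, a point of infinite order in $E(L)$ is not rational, and so it generates $L$, which has no other proper subfield. Finally, the multiplicity of the standard representation in $E(K)\otimes\QQ$ is $\rk E(L)-\rk E(\QQ)$ by Frobenius reciprocity.
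\end{proof}

For $r=1$, the conjugates of $P$ span a lattice of rank $n-1$ in $E(K)$ modulo torsion. If $p\nmid n$, the $p$-adic completion of its saturation is isomorphic to the kernel of the sum map $\ZZ_p^n\to\ZZ_p$, since that module is irreducible modulo $p$. We do not determine the lattice at the primes dividing $n$, nor the other constituents of $E(K)$.

\begin{thebibliography}{99}\small

\bibitem{bjpv} M.~Bansal, S.~Jha, A.~Pal and G.~Venkat, \emph{A $p$-converse theorem for real quadratic fields}, arXiv:2504.21799.

\bibitem{bd} M.~Bertolini and H.~Darmon, \emph{Euler systems and Jochnowitz congruences}, Amer. J. Math. \textbf{121} (1999).

\bibitem{bt} A.~Burungale and Y.~Tian, \emph{A rank-zero $2$-converse to the Gross-Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field}, arXiv:2611.11566.

\bibitem{bt_notes} A.~Burungale and Y.~Tian, \emph{Notes on the $p$-converse to the Gross-Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

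\bibitem{carayol} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986).

\bibitem{cornut_vatsal} C.~Cornut and V.~Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. \textbf{10} (2005).

\bibitem{dd} T.~Dokchitser and V.~Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. Reine Angew. Math. \textbf{658} (2011).

\bibitem{fls} N.~Freitas, B.~V. Le~Hung and S.~Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015).

\bibitem{fh} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995).

\bibitem{gross} B.~H. Gross, \emph{Kolyvagin's work on modular elliptic curves}, in $L$-functions and arithmetic, London Math. Soc. Lecture Note Ser. \textbf{153}, 1991.

\bibitem{kmr} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. \textbf{178} (2013).

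\bibitem{kolyvagin} V.~A. Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. \textbf{291} (1991).

\bibitem{liu_lorenzini} Q.~Liu and D.~Lorenzini, \emph{New points on curves}, Acta Arith. \textbf{186} (2018).

\bibitem{mazur} B.~Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. \textbf{18} (1972).

\bibitem{mazur_rubin} B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010).

\bibitem{milne} J.~S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., 2006.

\bibitem{milne_shih} J.~S. Milne and K.-y. Shih, \emph{The action of complex conjugation on a Shimura variety}, Ann. of Math. \textbf{113} (1981).

\bibitem{nekovar} J.~Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. \textbf{320}, 2007.

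\bibitem{ono_skinner} K.~Ono and C.~Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{134} (1998).

\bibitem{oa_goldfeld} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026, github.com/openai/math.

\bibitem{oa_converse} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, 2026, github.com/openai/math.

\bibitem{poonen_rains} B.~Poonen and E.~Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{rohrlich} D.~E. Rohrlich, \emph{Realization of some Galois representations of low degree in Mordell-Weil groups}, Math. Res. Lett. \textbf{4} (1997).

\bibitem{shimura} G.~Shimura, \emph{On the transformation formulas of theta series}, Amer. J. Math. \textbf{115} (1993).

\bibitem{skinner} C.~Skinner, \emph{A converse to a theorem of Gross, Zagier, and Kolyvagin}, Ann. of Math. \textbf{191} (2020).

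\bibitem{smith} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.

\bibitem{sun} Z.~Sun, \emph{Nonvanishing of $2$-primary Kolyvagin classes via simultaneous quadratic twists}, arXiv:2610.31631.

\bibitem{suresh} A.~Suresh, \emph{Realizing Galois representations in abelian varieties by specialization}, arXiv:2206.09778.

\bibitem{taylor} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. \textbf{98} (1989).

\bibitem{vw} T.~Vavasour and C.~Wuthrich, \emph{Mordell-Weil groups as Galois modules}, arXiv preprint, 2023.

\bibitem{wan} X.~Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma \textbf{3} (2015).

\bibitem{yzz} X.~Yuan, S.-W. Zhang and W.~Zhang, \emph{The Gross-Zagier formula on Shimura curves}, Ann. of Math. Stud. \textbf{184}, 2013.

\bibitem{szhang} S.-W. Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. \textbf{153} (2001).

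\bibitem{wzhang} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014).

\end{thebibliography}

\end{document}
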